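\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\hg}{\widehat{g}}
\newcommand{\hn}{\widehat{\nabla}}

\begin{document}
\title{A breakdown criterion for the Einstein--Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a breakdown criterion of Klainerman--Rodnianski type for self-gravitating perfect fluids, in every spacetime dimension $n+1\geq4$. A solution can be continued as long as the shear, expansion and vorticity of the fluid are bounded, provided that its thermodynamic state does not degenerate and its speed relative to the foliation stays away from that of light. For isentropic fluids, bounds on shear and expansion suffice. Nothing is assumed about the curvature, the pressure gradient, or the second fundamental form of the leaves. The criterion follows from a local curvature estimate in a backward cone.
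\end{abstract}

\maketitle

\section{Introduction}

Let $(\mathcal{M},g)$ be a time-oriented Lorentzian manifold of dimension $n+1\geq4$. The Einstein--Euler equations for a perfect fluid with future unit velocity $u$, pressure $p$ and specific entropy $S$ are
\begin{equation}\label{EE}
\Ric-\tfrac12Rg+\Lambda g=(\varrho+p)\,u^{\flat}\otimes u^{\flat}+pg,\qquad u(S)=0.
\end{equation}
The equation of state is given by the specific enthalpy $h(p,S)>0$, a smooth function on an open set $\mathcal{O}\subset\mathbb{R}^{2}$ with $h_{p}>0$. The energy density $\varrho$ and the sound speed $c_{s}$ are defined by $\varrho+p=h/h_{p}$ and $c_{s}^{-2}=\varrho_{p}$, and we assume $0<c_{s}\leq1$. The local Cauchy problem was solved by Choquet-Bruhat; see \cite{CB,Fr}, and \cite{Di} for a survey.

We ask which geometric quantities must become unbounded when a smooth solution of (\ref{EE}) breaks down. The general theory of symmetric hyperbolic systems \cite{Ma} gives an answer in wave coordinates. That answer involves all first derivatives of the metric and of the fluid variables, and so cannot distinguish a singularity from a failure of the coordinates.

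\subsection{Notation and conventions}

Put $\gamma=g+u^{\flat}\otimes u^{\flat}$, and split the spatial velocity gradient into its symmetric and skew parts,
\[
\gamma_{a}{}^{c}\gamma_{b}{}^{d}\nabla_{c}u_{d}=\theta_{ab}+\omega_{ab}.
\]
The tensor $\theta$ is the rate of strain, which consists of shear and expansion, and $\omega$ is the vorticity. We also set
\[
K=h^{-1}u,\qquad\vartheta=-hu^{\flat},\qquad\varphi=\log h,
\]
so that $\vartheta(K)=1$ and $g=-h^{-2}\vartheta^{2}+\gamma$. Tensors are measured with the Riemannian metric $g+2u^{\flat}\otimes u^{\flat}$, whose inner product is written $\langle\cdot,\cdot\rangle$. The symbols $\nabla$, $\Rm$, $\Ric$, $dV$ refer to $g$, and $g_{0}=-dt^{2}+|dx|^{2}$. The symbol $A\ast B$ stands for a sum of contractions of $A\otimes B$.

\subsection{Main results}

In vacuum, Anderson \cite{An2} showed that a constant mean curvature foliation persists while the spacetime curvature is bounded. Klainerman and Rodnianski lowered the hypothesis by one derivative.

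\begin{theorem}\label{tKR}{\bf (Klainerman--Rodnianski \cite{KR})}
Let a globally hyperbolic vacuum spacetime of dimension $3+1$ be foliated by compact hypersurfaces of constant mean curvature $\bar t\in[\bar t_{0},T)$, where $T<0$, with second fundamental form $k$ and lapse $N$. If $|k|+|\nabla\log N|$ is bounded, the gradient being taken along the leaves, then the spacetime and its foliation extend beyond $T$.
\end{theorem}

Wang \cite{Wa} replaced the bound by integrability in time, and Shao \cite{Sh} treated scalar and Maxwell fields. These proofs use a representation formula along light cones in four dimensions. A fluid also carries signals along sound cones and flow lines, and we know of no earlier criterion of this kind for (\ref{EE}). We prove the following one.

\begin{theorem}\label{tmain}
Let $(g,u,p,S)$ be a smooth solution of (\ref{EE}) on $\mathcal{M}=[0,T)\times\Sigma$, where $\Sigma$ is closed. Suppose the leaves $\Sigma_{\bar t}$ are spacelike and advance to the future, with lapse $N$ and unit normal $\nu$, and that
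\begin{equation}\label{nondeg}
\int_{0}^{T}\sup_{\Sigma_{\bar t}}N\,d\bar t<\infty,\qquad\sup_{\mathcal{M}}|g(u,\nu)|<\infty,\qquad(p,S)(\mathcal{M})\Subset\mathcal{O}.
\end{equation}
Assume one of the following:
\begin{itemize}
\item[(a)] $\sup_{\mathcal{M}}(|\theta|+|\omega|)<\infty$;
\item[(b)] $S$ is constant and $\sup_{\mathcal{M}}|\theta|<\infty$.
\end{itemize}
Then $\mathcal{M}$ is a relatively compact subset of a larger smooth solution. In particular, $\Rm$, $u$, $p$, $S$ and each of their covariant derivatives are bounded on $\mathcal{M}$.
\end{theorem}

The conditions (\ref{nondeg}) contain no derivatives of the solution. They say that a finite proper time elapses, that the fluid does not reach the speed of light relative to the leaves, and that the state stays in the domain of the equation of state. For $p=c_{s}^{2}\varrho$ with $c_{s}$ constant, the last one follows from the first and the bound on $\theta$, because $u(\log p)=-(1+c_{s}^{2})\,{\rm tr}\,\theta$. The foliation is otherwise arbitrary.

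Theorem \ref{tmain} is a consequence of a statement about one boundary point.

\begin{theorem}\label{tlocal}
Let $\mathcal{U}$ be the part of a ball about $0\in\mathbb{R}^{1+n}$ where $t<f(x)$, with $f(0)=0$ and ${\rm Lip}(f)<1$. Consider a smooth solution of (\ref{EE}) on $\mathcal{U}$ with $K=\partial_{t}$. Suppose that at the origin $g$ tends to $g_{0}$ and $(p,S)$ tends to a point of $\mathcal{O}$, and that $\partial_{t}g$, $d\vartheta$, $dS$ are bounded. Then the solution extends smoothly to a neighborhood of the origin, as a solution with $K=\partial_{t}$.
\end{theorem}

By the local existence theory, Theorem \ref{tlocal} reduces to a scale-invariant curvature estimate.

\begin{theorem}\label{test}
Under the hypotheses of Theorem \ref{tlocal}, let ${\rm Lip}(f)<\sigma<1$ and let $\mathcal{K}$ be a compact subset of $\{t<-\sigma|x|\}$. Then, for $0\leq j\leq n+8$,
\begin{equation}\label{est}
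\limsup_{r\to0}\ \sup_{r\mathcal{K}}\ r^{j+1}\left(|\nabla^{j-1}\Rm|+|\nabla^{j+1}(u,p,S)|\right)<\infty,
\end{equation}
where the curvature term is omitted for $j=0$.
\end{theorem}

The proof starts from the fact that the Euler equations remove the acceleration from $\mathcal{L}_{K}g$, so that bounded strain makes $K$ an approximate Killing field. The stationary Einstein equations are elliptic (compare \cite{MH}), and enough ellipticity survives to bound the connection up to the logarithm of a higher norm. The logarithm is then absorbed in an energy estimate, as in the work of Beale, Kato and Majda \cite{BKM}. The geometry of light cones and sound cones is not needed.

Part (b) is a relativistic counterpart of Ponce's criterion for incompressible flow \cite{Po}; see \cite{CF} for a criterion in magnetohydrodynamics that uses only the velocity. Since $\mathcal{L}_{K}\gamma=2\theta/h$, it also says that the metric $\gamma$ on the space of fluid particles stays smooth while its time derivative is bounded. For the Ricci flow this is \v{S}e\v{s}um's theorem \cite{Se}, which Kotschwar, Munteanu and Wang \cite{KMW} proved by local integral estimates. We do not decide whether the bounds in (a) and (b) can be weakened to integrability in time.

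Section \ref{s2} collects the structure equations and deduces Theorem \ref{tmain} from Theorem \ref{tlocal}. Section \ref{s3} proves Theorems \ref{test} and \ref{tlocal}.

\section{Basic theory of relativistic perfect fluids}\label{s2}

The system (\ref{EE}) is equivalent to the case $\varkappa=1$ of
\begin{gather}
\Ric=\varkappa\left((\varrho+p)\,u^{\flat}\otimes u^{\flat}+\frac{\varrho-p+2\Lambda}{n-1}\,g\right),\label{Ein}\\
(\varrho+p)\nabla_{u}u^{\flat}+dp+u(p)u^{\flat}=0,\qquad u(p)=-c_{s}^{2}(\varrho+p)\,{\rm tr}\,\theta,\qquad u(S)=0.\label{Eul}
\end{gather}
By the {\it dilation at scale $r$} of a solution we mean the solution whose components at $(t,x)$ are the old components at $(rt,rx)$. It multiplies $\varkappa$ by $r^{2}$, and $\partial_{t}g$, $d\vartheta$, $dS$ by $r$.

\subsection{The Cauchy problem}

Put $V=e^{-p}u^{\flat}$ and $U=(V,S)$. The pair $(g,U)$ determines $(u,p,S)$, and (\ref{Eul}) reads
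\begin{gather}
A^{abc}\nabla_{a}V_{c}=0,\qquad u^{a}\nabla_{a}S=0,\label{sym}\\
A^{abc}=\gamma^{ab}u^{c}+\gamma^{ac}u^{b}+u^{a}\left((\varrho+p)\gamma^{bc}+\frac{u^{b}u^{c}}{c_{s}^{2}(\varrho+p)}\right).\nonumber
\end{gather}
The form $A^{abc}\xi_{a}$ is symmetric, and it is positive definite if $\xi(u)>c_{s}|\xi|_{\gamma}$. This holds for every timelike covector with $\xi(u)>0$.

In wave coordinates, (\ref{Ein}) and (\ref{sym}) form a symmetric hyperbolic system that depends smoothly on $\varkappa$. We use the following standard consequences.

\begin{theorem}\label{tCB}{\bf (Choquet-Bruhat \cite{CB}, Kato \cite{Ka})}
Smooth data for (\ref{Ein})--(\ref{Eul}) that satisfy the constraints have a smooth globally hyperbolic development, which is geometrically unique in the domain of dependence. Suppose that $\varkappa\to0$ and that data on a closed disc converge in $C^{n+5}$ to flat data with a fluid at rest in a constant state of $\mathcal{O}$. Then on each compact subset of the Minkowskian domain of dependence of the open disc, the developments eventually exist in wave coordinates, are smooth, and converge in $C^{2}$ to the constant solution.
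\end{theorem}

\subsection{Comoving coordinates}

By (\ref{Eul}), $\mathcal{L}_{u}(hu^{\flat})=u(h)u^{\flat}+h\nabla_{u}u^{\flat}=-h_{p}\,dp$. Cartan's formula turns this into Lichnerowicz's form \cite{Li} of the Euler equations, the first of the identities
\begin{equation}\label{Lie}
\mathcal{L}_{K}\vartheta=K\lrcorner\,d\vartheta=-\frac{h_{S}}{h}\,dS,\qquad\mathcal{L}_{K}\gamma=\frac{2}{h}\,\theta,\qquad\mathcal{L}_{K}dS=0.
\end{equation}
On $u^{\perp}$ we have $d\vartheta=-2h\omega$.

\begin{proof}[Proof of Theorem \ref{tmain}, assuming Theorem \ref{tlocal}]
Choose coordinates $(t,x)\in\mathbb{R}\times\Sigma$ by flowing from $\Sigma_{0}$ along $K$. Then $K=\partial_{t}$ and $\vartheta=dt+\beta$, where $\beta$ and $\gamma$ are $t$-dependent tensors on $\Sigma$. Since the leaves are compact, each is a graph $t=f_{\bar t}(x)$. The functions $f_{\bar t}$ increase with $\bar t$, and they are uniformly bounded because $K(\bar t)\geq(hN)^{-1}$.

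By (\ref{Lie}), the metrics $\gamma$ are uniformly equivalent and $S$ is independent of $t$. Hence (\ref{Lie}) and (\ref{Eul}) bound $\partial_{t}\gamma$, $\partial_{t}\beta$, $\partial_{t}p$, and therefore $\partial_{t}g$. The form $d\vartheta$ is bounded in case (a) by (\ref{Lie}) and the bound on $\omega$. In case (b) it is independent of $t$.

The conormal of a leaf is $\vartheta-(\beta+df_{\bar t})$. So the bound on $g(u,\nu)$ gives a constant $v<1$ with
\begin{equation}\label{slope}
|\beta+df_{\bar t}|_{\gamma}\leq vh\quad\text{on }\Sigma_{\bar t}.
\end{equation}
Thus $f_{\bar t}$ converges uniformly to a Lipschitz function $f$, and $\mathcal{M}=\{0\leq t<f(x)\}$. The fields $\gamma,\beta,p,S$ are continuous on $\mathcal{M}$ and uniformly Lipschitz in $t$, so they extend continuously to the graph of $f$.

Fix a point of this graph. Multiply $h$ by a constant, which does not change (\ref{EE}), and make an affine change of coordinates, so that the point is the origin, $K=\partial_{t}$, and $h=1$, $\beta=0$, $\gamma=|dx|^{2}$ there. By (\ref{slope}), ${\rm Lip}(f)<1$ nearby. Theorem \ref{tlocal} gives a local extension.

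Two such extensions agree near any common point of the graph. Indeed, both are developments of a small spacelike disc in $\mathcal{M}$ whose domain of dependence has that point in its interior, and an isometry that preserves $K$ and fixes the disc is the identity in $(t,x)$. After shrinking, finitely many of them therefore glue to an extension across the whole graph.
\end{proof}

\subsection{The associated Riemannian metric}

We use the conformal factor familiar from static spacetimes, and define
\[
\hg=\vartheta^{2}+h^{-2/(n-2)}\gamma,\qquad P=\big(\hn\vartheta,\ K(\varphi)\big).
\]
Here $\hn$ is the connection of $\hg$. The field $K$ is the $\hg$-dual of $\vartheta$, so $2\hn\vartheta=\mathcal{L}_{K}\hg+d\vartheta$. Since $h$, $\vartheta$ and $\hg$ are algebraic functions of $g$ and $K$,
\begin{equation}\label{Pbound}
|P|\leq C(|\mathcal{L}_{K}g|+|d\vartheta|),\qquad|\hn P|\leq C(|\nabla^{2}U|+|\nabla U|^{2}).
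\end{equation}
Here and below $(p,S)$ ranges in a fixed compact subset of $\mathcal{O}$. Call a tensor {\it admissible} if it is built from $\hg$, $\hg^{-1}$, $\vartheta$ and smooth functions of $\varphi$.

\begin{proposition}\label{pell}
There are tensors $P_{1},P_{2}$, linear in $P$ with admissible coefficients, such that
\begin{equation}\label{ell}
\Delta_{\hg}\varphi={\rm div}_{\hg}P_{1}+Q_{1},\qquad\Ric(\hg)={\rm div}_{\hg}P_{2}+Q_{2},
\end{equation}
where $|Q_{1}|\leq C(|P||d\varphi|+|P|^{2}+|\Ric|)$ and $|Q_{2}|\leq C(|d\varphi|^{2}+|P|^{2}+|\Ric|)$.
\end{proposition}

\begin{proof}
Write $\equiv$ for equality modulo terms $\hn P$, $P\ast P$, $P\ast d\varphi$ with admissible coefficients. The tensors $g$ and $g^{-1}$ are admissible, so $\nabla-\hn$ is linear in $d\varphi$ and $\hn\vartheta$. Modulo such terms, $\Ric-\Ric(\hg)$ is therefore a universal expression in $\varphi$, $d\varphi$ and $\hn^{2}\varphi$. Now $d\varphi(K)$ is a component of $P$, and
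\[
\hn^{2}\varphi(K,\cdot)=d(K\varphi)-d\varphi(\hn K)\equiv0.
\]
So only the restrictions of $d\varphi$ and $\hn^{2}\varphi$ to $\ker\vartheta$ matter. All values of these restrictions occur for static metrics, where $\vartheta=dt$ and nothing depends on $t$. The formulas for warped products and conformal changes in that case give
\begin{equation}\label{static}
\Ric-\Ric(\hg)\equiv-\frac{n-1}{n-2}\,d\varphi\otimes d\varphi-(\Delta_{\hg}\varphi)\left(\frac{\hg-\vartheta^{2}}{n-2}+h^{-\frac{2(n-1)}{n-2}}\vartheta^{2}\right).
\end{equation}
By the Ricci identity for $\vartheta$, we have $\Ric(\hg)(K,K)\equiv0$. Evaluating (\ref{static}) on $(K,K)$ yields
\[
\Delta_{\hg}\varphi\equiv-h^{\frac{2(n-1)}{n-2}}\Ric(K,K),
\]
and we substitute this back into (\ref{static}). Finally, an admissible multiple of $\hn P$ is a divergence up to terms $P\ast P$ and $P\ast d\varphi$.
\end{proof}

\section{Fluids with bounded velocity gradient}\label{s3}

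\subsection{Harmonic coordinates}

Let $m=n+1$ and $q=4m$, and let $\Omega'\Subset\Omega$ be bounded open subsets of $\mathbb{R}^{m}$. The first lemma is a version of the harmonic radius estimate of Anderson \cite{An1} and Anderson--Cheeger \cite{AC}, and we follow their argument.

\begin{lemma}\label{lharm}
For every $\eta>0$ there is $\varepsilon>0$ with the following property. Let $\hg$ be a smooth metric on $\Omega$ with $|\hg_{ab}-\delta_{ab}|\leq\varepsilon$ and $\Ric(\hg)={\rm div}_{\hg}P_{2}+Q_{2}$, where $\|P_{2}\|_{L^{\infty}}+\|Q_{2}\|_{L^{q}}\leq\varepsilon$. Then $\Omega'$ carries harmonic coordinates $y$, with $|y-{\rm id}|\leq\eta$, in which $\hg_{ab}-\delta_{ab}$ has norm at most $\eta$ in $L^{\infty}\cap W^{1,q}$.
\end{lemma}

\begin{proof}
Take a sequence of such metrics with $\varepsilon\to0$. In any harmonic chart, each component $v=\hg_{cd}-\delta_{cd}$ satisfies
\begin{equation}\label{div}
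\partial_{a}(\hg^{ab}\partial_{b}v)=\partial_{a}F^{a}+G,
\end{equation}
with $|F|\leq C|P_{2}|$ and $|G|\leq C(|\partial\hg|^{2}+|P_{2}|^{2}+|Q_{2}|)$. If the metrics are uniformly elliptic and bounded in $W^{1,q}$ in these charts, then $G$ is bounded in $L^{q/2}$, which embeds compactly in $W^{-1,q}$, and $F\to0$ uniformly. By the interior $W^{1,q}$ estimate, a subsequence converges strongly in $W^{1,q}_{\rm loc}$. The limit is weakly Ricci-flat, hence smooth.

We claim that the $W^{1,q}$ harmonic radius is bounded below on compact subsets of $\Omega$. Otherwise its ratio to the distance from $\partial\Omega''$ has infimum tending to zero, for some $\Omega''\Subset\Omega$. Rescale at points minimizing this ratio so that the harmonic radius there is $1$. This only decreases the norms of $P_{2}$ and $Q_{2}$. We obtain a complete limit in the strong $W^{1,q}$ topology. It is isometric to $\mathbb{R}^{m}$, because the bi-Lipschitz constants of the original coordinates tend to $1$. The harmonic radius is continuous in this topology \cite{AC} and is infinite on $\mathbb{R}^{m}$, a contradiction.

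Hence a subsequence of the unscaled metrics converges strongly in $W^{1,q}$ in harmonic charts of fixed size. In each chart the original coordinates converge uniformly to a local isometry into $\mathbb{R}^{m}$. Let $y$ be $\hg$-harmonic on a smooth domain between $\Omega'$ and $\Omega$, with boundary values ${\rm id}$. The energy estimate and the De Giorgi--Nash theorem give $y\to{\rm id}$ locally uniformly. In the harmonic charts $\hg^{ab}\partial_{a}\partial_{b}y=0$, so by Schauder's estimates $y$ converges in $C^{2}$ to the same local isometries. The lemma follows.
\end{proof}

\begin{lemma}\label{llog}
For every $\eta\in(0,1)$ there is $\varepsilon>0$ with the following property. Consider a smooth solution of (\ref{Ein})--(\ref{Eul}) on $\Omega$ with $K=\partial_{t}$ and
\[
|g-g_{0}|+|\Ric|\leq\varepsilon,\qquad|\partial_{t}g|+|d\vartheta|+|dS|\leq\kappa\leq\varepsilon.
\]
Then the conclusion of Lemma \ref{lharm} holds for the associated metric $\hg$, and in the coordinates $y$ we have on $\Omega'$
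\begin{equation}\label{log}
|\partial g|+|\partial U|\leq\eta+C\kappa\log(2+L),\qquad L=\sup_{\Omega}\big(|\nabla^{2}U|+|\nabla U|^{2}\big),
\end{equation}
with $C$ independent of $\eta$, $\varepsilon$ and $\kappa$.
\end{lemma}

\begin{proof}
We pass to slightly smaller domains as needed. By (\ref{Pbound}), $|P|\leq C\kappa$. Also $|\varphi|+|\hg_{ab}-\delta_{ab}|\leq C\varepsilon$. In the original coordinates, the first equation in (\ref{ell}) is in divergence form, with leading coefficients $C\varepsilon$-close to those of the Laplacian. The Calder\'on--Zygmund estimate gives $\|d\varphi\|_{L^{2q}}\leq C\varepsilon$. Therefore $\|Q_{2}\|_{L^{q}}\leq C\varepsilon$, and Lemma \ref{lharm} applies.

In the coordinates $y$, each of the functions $v=\hg_{cd}-\delta_{cd}$ and $v=\varphi$ satisfies (\ref{div}), and $\|v\|_{W^{1,q}}+\|G\|_{L^{2m}}$ tends to zero with $\varepsilon$. Since $W^{1,q}\subset C^{3/4}$, the coefficients are bounded in $C^{3/4}$, and (\ref{Pbound}) gives
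\[
|F|\leq C\kappa,\qquad[F]_{C^{3/4}}\leq C(1+L).
\]
Freeze the coefficients at a point $y_{0}$ and subtract $F(y_{0})$ from $F$. The Newtonian representation formula, with a cutoff, gives
\begin{align*}
|\partial v(y_{0})|\leq{}&C\big(\|v\|_{W^{1,q}}+\|G\|_{L^{2m}}+\kappa\big)\\
&+C\int\frac{|F(y)-F(y_{0})|+|y-y_{0}|^{3/4}|\partial v(y)|}{|y-y_{0}|^{m}}\,dy.
\end{align*}
The second part of the integral is at most $C\|\partial v\|_{L^{q}}$. The first is at most
\[
C\int_{0}^{C}\min\{\kappa,(1+L)r^{3/4}\}\,\frac{dr}{r}\leq C\kappa\log(2+L)+C\kappa\log(2/\kappa).
\]
This bounds $\partial\hg$ and $\partial\varphi$. Finally, $|\partial\vartheta|\leq C(|P|+|\partial\hg|)$ and $|dp|\leq C(|d\varphi|+|dS|)$, and (\ref{log}) follows.
\end{proof}

\subsection{Evolution equations}

Fix $s=2n+10$. Let $W=\nabla^{s}U$. Differentiating (\ref{sym}) $s$ times and commuting derivatives, we see that $W$ satisfies the same symmetric system with a source bounded by $C\mathcal{F}$, where
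\begin{equation}\label{F}
\mathcal{F}=|\nabla^{s-1}\Rm|+\sum_{i=0}^{s-2}|\nabla^{i}\Rm||\nabla^{s-1-i}U|+\sum_{\substack{i_{1}+\cdots+i_{l}=s+1\\ l\geq2,\ i_{1},\ldots,i_{l}\geq1}}|\nabla^{i_{1}}U|\cdots|\nabla^{i_{l}}U|.
\end{equation}
Define
\[
J_{1}^{a}=A^{abc}\langle\nabla^{s}V_{b},\nabla^{s}V_{c}\rangle+u^{a}|\nabla^{s}S|^{2},
\]
with the inner product taken in the $s$ derivative indices. The covariant derivatives of $A$, $u$ and $\langle\cdot,\cdot\rangle$ are bounded by $C|\nabla U|$. Hence
\begin{equation}\label{J1}
|\Div J_{1}|\leq C|W|\,\mathcal{F}.
\end{equation}

The Bianchi identities express $\nabla^{a}\nabla_{a}\Rm$ as $\Rm\ast\Rm$ plus a linear expression in $\nabla^{2}\Ric$. For $Z=\nabla^{s-2}\Rm$, put
\[
J_{2}^{a}=-\langle\nabla^{a}Z,\nabla_{u}Z\rangle+\tfrac12u^{a}g^{bc}\langle\nabla_{b}Z,\nabla_{c}Z\rangle.
\]
Its divergence is at most $C|\nabla Z|(|\nabla^{a}\nabla_{a}Z|+|\Rm||Z|+|\nabla U||\nabla Z|)$. Commuting derivatives, we obtain
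\begin{equation}\label{J2}
|\Div J_{2}|\leq C|\nabla Z|\Big(|\nabla U||\nabla Z|+\sum_{i+j=s-2}|\nabla^{i}\Rm||\nabla^{j}\Rm|+|\nabla^{s}\Ric|\Big).
\end{equation}
If $\xi$ ranges in a closed cone of timelike covectors with $\xi(u)>0$, then
\begin{equation}\label{pos}
\xi(J_{1})\geq c|\xi||W|^{2},\qquad\xi(J_{2})\geq c|\xi||\nabla Z|^{2}.
\end{equation}

\subsection{Local curvature estimates}

We now assume the hypotheses of Theorem \ref{test}. We shall choose a small $\eta>0$, and then $\varepsilon\leq\eta$ much smaller. Put $\tau=-t$. After one dilation, the cone $\{\sigma|x|\leq\tau,\ 0<\tau\leq2\}$ lies in $\mathcal{U}$, and on it
\begin{equation}\label{small}
\varkappa+|\Ric|+|g-g_{0}|+|\partial_{t}g|+|d\vartheta|+|dS|\leq\varepsilon.
\end{equation}
Constants $c,C$ depend only on $n$, $\sigma$, $\Lambda$ and the equation of state near the limiting state. Constants $C_{0}\geq1$ may also depend on $\eta$ and on the solution on the compact part $\tau\geq\frac12$ of the cone. No constant depends on the parameter $r\in(0,\frac18)$ introduced next. Set
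\[
H=(r^{2}+\sigma^{2}|x|^{2})^{1/2},\qquad\delta=\tau-H,\qquad D_{r}=\{H<\tau<1\}.
\]
The closure of $\{H<\tau<2\}$ is compact in $\mathcal{U}$, so we may define
\begin{equation}\label{Theta}
\Theta=\sup_{\{H<\tau<2\}}\delta^{s+1}\big(|\nabla^{2}U|+|\nabla U|^{2}\big),\qquad\lambda=\eta\log(2+\Theta),\qquad\frac1\ell=\frac1\delta+\lambda.
\end{equation}

The proof of Theorem \ref{test} has four parts.
\begin{itemize}
\item[{\bf (a)}] The connection is small at the length scale $\ell$ (Lemma \ref{lconn}).
\item[{\bf (b)}] Weighted interpolation inequalities hold at that scale (Lemma \ref{lint}).
\item[{\bf (c)}] They close the energy estimate (Lemma \ref{len}).
\item[{\bf (d)}] The energy estimate controls $\lambda$ (Lemma \ref{llam}).
\end{itemize}

\begin{lemma}\label{lconn}
If $\varepsilon$ is small in terms of $\eta$, then for each $z\in D_{r}$ the ball $B(z,\delta(z)/8)$ carries coordinates in which $\hg$ is within a factor $2$ of the Euclidean metric and $|\partial g|+|\partial U|+|\nabla U|\leq\eta/\ell$.
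\end{lemma}

\begin{proof}
On $B(z,\delta(z)/4)$ the function $\delta$ is comparable to $\delta(z)$. Dilate this ball to unit size and apply Lemma \ref{llog}, with $\kappa=\varepsilon\delta(z)/4$ and with $c\eta$ in place of $\eta$. Scaling back, the left side of the claimed inequality is at most
\[
\frac{\eta}{2\delta}+C\varepsilon\log(2+\Theta\delta^{-s-1})\leq\frac{\eta/2+C\varepsilon}{\delta}+\frac{C\varepsilon}{\eta}\,\lambda.
\]
It suffices to take $\varepsilon\leq c\eta^{2}$.
\end{proof}

Let $\sigma_{1}=(1+\sigma)/2$, and introduce on $D_{r}$
\[
\chi=\min\left\{1,\frac{\delta}{(1-\sigma_{1})\tau}\right\},\qquad w=\tau e^{\lambda\tau}\chi^{2s+1},\qquad d\mu=w\,\ell^{-2s-1}dV.
\]
Then, almost everywhere,
\begin{align*}
-d\log w&=\Big(\frac1\tau+\lambda\Big)dt+\mathbf{1}_{\{H>\sigma_{1}\tau\}}\frac{2s+1}{\delta}\Big(\frac{H}{\tau}\,dt+dH\Big),\\
-d\log\ell&=\frac{\ell}{\delta^{2}}\,(dt+dH).
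\end{align*}
Since $|dH|\leq\sigma$, both covectors lie in the convex cone of all $\xi_{0}\,dt+\xi'\cdot dx$ with $|\xi'|\leq(\sigma/\sigma_{1})\xi_{0}$. For small $\varepsilon$, (\ref{pos}) holds on this cone. Where $H\leq\sigma_{1}\tau$, the functions $\delta$ and $\tau$ are comparable. Therefore
\begin{equation}\label{dw}
c/\ell\leq|d\log w|\leq C/\ell,\qquad c/\ell\leq|d\log(w\ell^{2})|\leq C/\ell.
\end{equation}
We have $\chi/\ell\leq C(1+\lambda\tau)/\tau$ everywhere, and $\chi/\ell\geq1+\lambda$ where $\frac12\leq\tau\leq1$ and $|x|\leq c$. Hence
\begin{equation}\label{mass}
c(1+\lambda)^{2s}e^{\lambda}\leq\mu(D_{r})\leq C\int_{r}^{1}\tau^{n-2s}e^{2\lambda\tau}\,d\tau,
\end{equation}
and
\begin{equation}\label{bdry}
\int_{\overline{D}_{r}\cap\{\tau=1\}}w\,\ell^{-2s}\,dx\leq C(1+\lambda)^{2s}e^{\lambda}\leq C\mu(D_{r}).
\end{equation}
Let $\|\cdot\|_{\alpha}$ be the $L^{\alpha}$ norm for the probability measure $\mu/\mu(D_{r})$. The quantities to be estimated are
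\[
X_{j}=\ell^{j+1}|\nabla^{j+1}U|,\qquad Y_{j}=\ell^{j+1}|\nabla^{j-1}\Rm|\quad(j\geq1),\qquad E=\|X_{s-1}\|_{2}+\|Y_{s}\|_{2}.
\]
They are finite for each $r$. We put $X_{0}=Y_{0}=\eta$, so that $\ell|\nabla U|\leq X_{0}$. The next lemma is a weighted form of Hamilton's interpolation inequality \cite[Section 12]{Ha}.

\begin{lemma}\label{lint}
For $1\leq j\leq k\leq s$,
\begin{equation}\label{GN}
\|X_{j}\|_{2k/j}\leq C\eta^{1-j/k}\big(\|X_{k}\|_{2}+C_{0}\big)^{j/k},
\end{equation}
and the same holds for $Y$.
\end{lemma}

\begin{proof}
Let $j<k$ and $\alpha=2k/j$. We claim that
\begin{equation}\label{ibp}
\int X_{j}^{\alpha}\,d\mu\leq C\int X_{j-1}X_{j}^{\alpha-2}(X_{j}+X_{j+1})\,d\mu+C_{0}\,\mu(D_{r}),
\end{equation}
and likewise for $Y$. For $X$, write one factor $\nabla^{j+1}U$ as $\nabla(\nabla^{j}U)$ and integrate by parts. A derivative that falls on the weights or on the inner product costs $C/\ell$, by (\ref{dw}) and Lemma \ref{lconn}. There is no boundary term on $\delta=0$, and the one on $\tau=1$ is controlled by (\ref{bdry}). The same argument applies to $Y_{j}$ for $j\geq2$.

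For $Y_{1}$, take a cover of $D_{r}$ of bounded multiplicity by the balls of Lemma \ref{lconn}, and a subordinate partition of unity with gradients at most $C/\delta\leq C/\ell$. In each ball write one factor $\Rm$ as $\partial\Gamma+\Gamma\ast\Gamma$, where the Christoffel symbols satisfy $|\Gamma|\leq C\eta/\ell$. Integrate the term $\partial\Gamma$ by parts, use $|\partial\Rm|\leq C(|\nabla\Rm|+|\Rm|/\ell)$, and sum. This proves (\ref{ibp}).

Put $a_{j}=\|X_{j}\|_{2k/j}$ or $\|Y_{j}\|_{2k/j}$, with $a_{0}=\eta$. By (\ref{ibp}) and H\"older's inequality, for $1\leq j<k$ either $a_{j}\leq C_{0}$ or $a_{j}^{2}\leq Ca_{j-1}(a_{j}+a_{j+1})$. In both cases the numbers
\[
b_{j}=a_{0}+\cdots+a_{j}+\eta(C_{0}/\eta)^{j}
\]
satisfy $b_{j}^{2}\leq Cb_{j-1}b_{j+1}$. Since $b_{0}=2\eta$, this gives $b_{j}\leq C\eta^{1-j/k}b_{k}^{j/k}$. The case $j=k-1$ and Young's inequality give $b_{k}\leq C(a_{k}+C_{0})$, with a new $C_{0}$.
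\end{proof}

In particular,
\begin{equation}\label{low}
\|X_{j}\|_{2}\leq C(E+C_{0})\quad(j\leq s-1),\qquad\|Y_{j}\|_{2}\leq C(E+C_{0})\quad(j\leq s).
\end{equation}
Let $\Pi$ be a product of $l\geq1$ factors $X_{j}$, $Y_{j}$ whose indices add up to at most $s-1$, or of $l$ factors $Y_{j}$ whose indices add up to at most $s$. By H\"older's inequality and (\ref{GN}), with $k=s-1$ or $k=s$,
\begin{equation}\label{prod}
\|\Pi\|_{2}\leq C\eta^{l-1}(E+C_{0}).
\end{equation}

\begin{lemma}\label{len}
If $\eta$ is small, then $E\leq C_{0}$.
\end{lemma}

\begin{proof}
Apply the divergence theorem to $wJ_{1}$ on $D_{r}$. By (\ref{J1}), (\ref{pos}), (\ref{dw}) and (\ref{bdry}),
\[
\|X_{s-1}\|_{2}^{2}\leq C\|X_{s-1}\|_{2}\,\|\ell^{s+1}\mathcal{F}\|_{2}+C_{0}.
\]
By (\ref{F}), the function $\ell^{s+1}\mathcal{F}$ is at most the sum of $Y_{s}$, the products $Y_{i+1}X_{s-2-i}$, and the products $X_{i_{1}-1}\cdots X_{i_{l}-1}$ with $l\geq2$. In each product the indices add up to at most $s-1$. So (\ref{prod}) gives
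\begin{equation}\label{e1}
\|X_{s-1}\|_{2}\leq C\|Y_{s}\|_{2}+C\eta E+C_{0}.
\end{equation}
Next apply the divergence theorem to $w\ell^{2}J_{2}$. By (\ref{J2}),
\[
\|Y_{s}\|_{2}^{2}\leq C\|Y_{s}\|_{2}\Big\|\eta Y_{s}+\sum_{i+j=s-2}Y_{i+1}Y_{j+1}+\ell^{s+2}|\nabla^{s}\Ric|\Big\|_{2}+C_{0}.
\]
By (\ref{Ein}) and $\ell\leq1$, the last term inside the norm is at most $C\varkappa$ times a sum of products of $X_{j}$'s whose indices add up to at most $s-1$. Since $\varkappa\leq\eta$, (\ref{prod}) gives
\begin{equation}\label{e2}
\|Y_{s}\|_{2}\leq C\eta E+C_{0}.
\end{equation}
From (\ref{e1}) and (\ref{e2}) we get $E\leq C\eta E+C_{0}$, where $C$ does not depend on $\eta$.
\end{proof}

We fix such an $\eta$ with $\eta\leq1/(8s)$, and then $\varepsilon$. Let $z\in D_{r}$ have $\tau(z)\leq\frac12$. On $B(z,\ell(z)/4)$ the functions $w$ and $\ell$ vary by bounded factors, so this ball has $\mu$-measure at least $cw(z)\ell(z)^{n-2s}$. Every tensor $B$ satisfies $|d|B||\leq|\nabla B|+C|B|/\ell$. We apply the scalar Sobolev inequality on this ball at most $m$ times, and use (\ref{low}) and Lemma \ref{len}. The result is
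\begin{equation}\label{point}
(X_{j}+Y_{j})^{2}(z)\leq\frac{C_{0}\,\mu(D_{r})}{w(z)\,\ell(z)^{n-2s}},\qquad1\leq j\leq s-1-m=n+8.
\end{equation}

\begin{lemma}\label{llam}
We have $e^{\lambda}\leq C_{0}r^{-1/4}$ and $\mu(D_{r})\leq C_{0}r^{n+1-2s}$.
\end{lemma}

\begin{proof}
The region $\tau\geq\frac12$ contributes at most $C_{0}$ to $\Theta$. In the rest of $D_{r}$,
\[
w\geq\delta^{2s+2},\qquad|\nabla^{2}U|+|\nabla U|^{2}\leq\ell^{-2}(X_{1}+1).
\]
Hence (\ref{point}) and (\ref{mass}) give
\[
2+\Theta\leq C_{0}(1+\lambda)^{2}+C_{0}\,\mu(D_{r})^{1/2}\leq C_{0}\,e^{\lambda}r^{-s}=C_{0}(2+\Theta)^{\eta}r^{-s}.
\]
It follows that $2+\Theta\leq C_{0}r^{-2s}$, and so $e^{\lambda}\leq C_{0}r^{-2s\eta}\leq C_{0}r^{-1/4}$. For $r\leq\tau\leq1$ we then have
\[
e^{2\lambda\tau}\leq C_{0}r^{-\tau/2}=C_{0}\,\tau^{-\tau/2}(\tau/r)^{\tau/2}\leq C_{0}(\tau/r)^{1/2}.
\]
Inserting this in (\ref{mass}) proves the second inequality.
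\end{proof}

\begin{proof}[Proof of Theorem \ref{test}]
Choose $a>0$ so that $\tau>(a^{2}+\sigma^{2}|x|^{2})^{1/2}$ on $\mathcal{K}$, and work on $D_{ar}$. By Lemma \ref{llam}, $\lambda r\to0$ as $r\to0$. So on $r\mathcal{K}$ the functions $\delta$, $\ell$ and $w$ are all comparable to $r$, with constants depending on $\mathcal{K}$. By the same lemma, the right side of (\ref{point}) is bounded there independently of $r$. This is (\ref{est}) for $j\geq1$. The case $j=0$ follows from Lemma \ref{lconn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tlocal}]
Fix ${\rm Lip}(f)<\sigma<1$ and $1<b<1/\sigma$. The disc $\mathcal{S}=\{t=-1,\ |x|\leq b\}$ has neighborhoods $\Omega'\Subset\Omega\Subset\{t<-\sigma|x|\}$. Consider the dilations of the solution at scales $r\to0$.

By Lemma \ref{llog} there are $\hg$-harmonic coordinates $y_{r}\to{\rm id}$ on $\Omega'$ in which $\hg_{ab}\to\delta_{ab}$. By Theorem \ref{test}, the curvature of $\hg$ and its first $n+7$ covariant derivatives are bounded on $\Omega$, as are the first $n+9$ covariant derivatives of $U$. Elliptic regularity then bounds $\hg$, $g$ and $U$ in $C^{n+8}$ near $\mathcal{S}$, in the coordinates $y_{r}$. A subsequence converges in $C^{n+7}$. In the limit $(p,S)$ is constant. Moreover $K=\partial/\partial y^{0}$ in the limit, because the flow of $K$ is translation in $t$ and $y_{r}\to{\rm id}$. So the limit is Minkowski space with a fluid at rest.

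Apply Theorem \ref{tCB} to the data induced on $\mathcal{S}_{r}=y_{r}^{-1}(\mathcal{S})$. Since $b>1$, the origin is an interior point of the Minkowskian domain of dependence of $\mathcal{S}$. For small $r$ we obtain a smooth development, close to the constant solution, on a fixed neighborhood of the solid cone $\{|y'|\leq-y^{0}\leq1\}$.

Extend $(t,x)$ from $\mathcal{S}_{r}$ to this development by $K(t)=1$ and $K(x)=0$. The disc $\mathcal{S}_{r}$ is almost orthogonal to $K$, so $x|_{\mathcal{S}_{r}}$ is a local diffeomorphism whose bi-Lipschitz constant tends to $1$. It is uniformly close to the identity, and hence injective on a slightly smaller disc. Thus $(t,x)$ is a chart on the development that covers a neighborhood of the origin.

Finally, take a point of $\mathcal{U}$ close to the origin. Since $g$ is close to $g_{0}$ and ${\rm Lip}(f)<1$, every past inextendible causal curve from this point crosses $\mathcal{S}_{r}$. By geometric uniqueness the two solutions agree there, under an isometry that fixes $\mathcal{S}_{r}$ and preserves $K$. This isometry is the identity in $(t,x)$. The development is therefore the required extension.
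\end{proof}

\end{document}
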